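# Directed Steiner Forest below $n^{2/3}$, offline and online

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time $O(n^{7/11+\varepsilon})$-competitive algorithm for online Directed Steiner Forest with arbitrary edge costs. No online ratio $n^{1-\Omega(1)}$ was known. The result also improves the best *offline* approximation ratio, $O(n^{2/3+\varepsilon})$, which dates from 2011. For unit costs we obtain $\tilde O(\sqrt n)$, both offline and online. This second bound extends to distance preservers and to offline pairwise spanners with polynomially bounded integer lengths.

## 1. Introduction

In *Directed Steiner Forest* (DSF) we are given a simple digraph $G=(V,E)$ with $n$ vertices and nonnegative edge costs, together with demands $(s,t)$. We must buy a cheapest subgraph containing an $s$–$t$ path for every demand. In the online problem, $G$ is known, demands arrive one at a time, and purchases are irrevocable. As in earlier work, the adversary is oblivious and costs are measured in expectation.

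In the *pairwise spanner* problem, edges have unit costs and nonnegative lengths. A demand $(s,t,D)$ asks for an $s$–$t$ path of length at most $D$. The case $D=d_G(s,t)$ is the *distance preserver* problem.

### Previous results

The best known ratios in terms of $n$, up to polylogarithmic factors, were as follows.

| Problem | Offline | Online |
|---|---|---|
| DSF, arbitrary costs | $n^{2/3+\varepsilon}$, Berman et al. [3] | no $n^{1-\Omega(1)}$ bound |
| DSF, unit costs | $n^{4/7+\varepsilon}$, Abboud–Bodwin [1] | $n^{3/5+\varepsilon}$, Bodwin–Le [5] |
| Pairwise spanners and preservers, unit lengths | $n^{3/5+\varepsilon}$, Chlamtáč et al. [9] | $n^{2/3+\varepsilon}$ [14] |
| The same, general lengths | $n^{4/5}$ [14] | $n^{4/5}$ [14] |

For DSF with $k$ demands, the ratio $\tilde O(k^{1/2+\varepsilon})$ is known offline [8] and online [7].

Grigorescu, Lin and Quanrud [14] asked for an $o(n)$-competitive algorithm for arbitrary costs. They and Bodwin and Le [5] also asked whether the gap between the online and offline unit-cost bounds can be closed. Hoppenworth, Long, Mahabadi and Tarnawski [16] recently proved an $\exp(\Omega(\sqrt{\log n}))$ online lower bound, and they list the DSF bounds above as the current state of the art.

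### New results

**Theorem 1.** For every fixed $\varepsilon>0$, online DSF with arbitrary costs has a randomized polynomial-time $O(n^{7/11+\varepsilon})$-competitive algorithm. In particular, offline DSF has an $O(n^{7/11+\varepsilon})$-approximation.

**Theorem 2.** Suppose costs are unit and lengths are nonnegative integers bounded by a fixed polynomial in $n$. There are randomized polynomial-time algorithms with the following guarantees.

1. Offline pairwise spanner has an $\tilde O(\sqrt n)$-approximation.
2. For any $\delta\in(0,1]$, an online algorithm pays $\tilde O(\sqrt n/\delta)\cdot\mathrm{OPT}$ and serves each demand by a path of length at most $D+\delta(D-d_G(s,t))$.

In particular, online unit-cost DSF and online distance preservers have competitive ratio $\tilde O(\sqrt n)$, with no relaxation of the constraints.

These theorems answer both questions, in each case with an online ratio below the previous offline one.

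### Idea of Theorem 1

Normalize the optimum $H$ to have cost at most $1$. Its demand paths of cost about $\ell$ are all hit by $\tilde O(1/\ell)$ unknown *roots*. Junction trees handle large $\ell$. For smaller $\ell$, earlier algorithms balance LP rounding against uniform sampling of roots, and this leads to $n^{2/3}$.

We instead learn where the roots are. While a demand is unserved, each candidate root $v$ has a cut explaining why the demand cannot be routed through $v$. For each edge $f$ of that cut, we record $v$ in a weighted *list* belonging to $f$. Multiplicative updates keep every list small. They also prevent any one edge from accounting for too much of one root's failure. A root of $H$ that keeps failing therefore appears in the lists of many edges of $H$. A fractional choice of a few lists then covers all such roots, and sampling from these lists is cheaper than sampling from $V$.

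We use several established techniques: root sampling and cut counting [3, 11, 12], junction trees and their rounding [7, 8, 13], and online multiplicative updates [2, 6]. Using one element of the optimum to locate others is inspired by [4, 10].

Theorem 1 uses only one external result.

**Height reduction [15, 17].** Consider an in- or out-arborescence of cost $C$ on at most $n$ vertices, and an integer $h\ge1$. The metric closure contains an arborescence with the same root and orientation that includes all these vertices, has height at most $h$, and costs $O(hn^{1/h})C$.

Throughout, $n$ is sufficiently large, and demands are distinct, feasible and have $s\ne t$. We describe the algorithms with real arithmetic. Inverse-polynomial precision changes only constants.

## 2. Setup and rounding tools

### 2.1 Phases and parameters

**Proposition 3.** Fix an integer $h\ge1$. There is a randomized polynomial-time procedure, called a *phase*, that is given $B>0$ and serves demands until it aborts, if it ever does. Its expected cost is $\tilde O(n^{7/11+1/h})B$. If $B\ge\mathrm{OPT}$, it aborts with probability at most $1/4$.

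Theorem 1 follows by taking $h>1/\varepsilon$ and doubling. Buy all zero-cost edges. At the first demand they do not serve, set $B$ to the smallest positive edge cost. After each abort, double $B$ and start a fresh phase at the current demand. If $B$ exceeds the total cost of $G$, buy all of $G$. The guesses below $\mathrm{OPT}$ sum to $O(\mathrm{OPT})$. The remaining guesses have expected sum at most $\sum_{j\ge0}4^{-j}2^{j+1}\mathrm{OPT}=O(\mathrm{OPT})$.

Within a phase, delete edges costing more than $B$ and use the costs
$$c_e=\max\left\{\frac{\mathrm{cost}(e)}{2B},\ \frac1{2n^2}\right\}.$$
True costs are at most $2Bc_e$. If $B\ge\mathrm{OPT}$, the optimum $H$ satisfies $c(H)\le1$.

Write $\operatorname{dist}$ for distance under $c$, and put
$$\mathrm{In}_\ell(v)=\{u:\operatorname{dist}(u,v)\le\ell\},\qquad \mathrm{Out}_\ell(v)=\{u:\operatorname{dist}(v,u)\le\ell\}.$$
Let $E(X,Y)$ denote the set of edges from $X$ to $Y$. Set
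$$\alpha=n^{7/11},\qquad r=n^{1/11},\qquad Q=r^2,\qquad \Lambda=10\ln n .$$
A *scale* is a number $\ell=2^{-i}/\alpha\ge n^{-2}$, where $i\ge0$ is an integer. For each scale put
$$L=n^2\ell/\alpha,\qquad A=\alpha^2\ell/Q .$$
We suppress the dependence on $\ell$. The exponents are chosen so that
$$L\le\alpha r,\qquad n\ell L/Q=A^2. \tag{1}$$

### 2.2 Samples

Let $w$ be a nondecreasing vector of edge weights. Its increments may depend on the entire past, and its initial value counts as an increment from zero. A *sample* of $w$ is a growing edge set $F$: whenever $w_e$ increases by $\Delta$, a fresh coin adds $e$ to $F$ with probability $1-e^{-\Lambda\Delta}$.

Thus $\Pr[e\in F]\le\Lambda\,\mathbb E w_e$. The union of samples of $w$ and $w'$, drawn with separate coins, is a sample of $w+w'$.

A *ball* is a set $\mathrm{In}_\ell(v)$, $\mathrm{In}_{2\ell}(v)$ or $\mathrm{Out}_\ell(v)$, where $\ell$ is a scale. We say that $F$ *represents* $w$ if the following holds for every ball $Y$ and every $X\subseteq Y$:

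> Each of $E(X,Y\setminus X)$ and $E(Y\setminus X,X)$ either meets $F$ or has $w$-weight at most $|X|$.

**Lemma 4.** With probability at least $1-n^{-7}$, a sample of $w$ represents $w$ at all times.

*Proof.* For a fixed edge set $C$, the process $e^{\Lambda w(C)}\mathbf 1[F\cap C=\emptyset]$ is a nonnegative martingale starting at $1$. It ever exceeds $e^{\Lambda j}$ with probability at most $n^{-10j}$. Take a union bound over the $O(n\log n)$ balls, the two directions, and the at most $n^j$ sets $X$ of each size $j\ge1$. ∎

### 2.3 Keys

A *key* is an independent uniform random number in $[0,1/\Lambda]$. We use two facts.

**(K1)** If $a_i\ge0$ and $\sum_i a_i\ge1$, then some key satisfies $U_i\le a_i$, except with probability at most $n^{-10}$.

**(K2)** For fixed $j$ and $a\ge n^{-O(1)}$, we have $\Pr[U_1\cdots U_j\le a]=\tilde O(a)$.

The first follows from $\Pr[U_i>a_i]\le e^{-\Lambda a_i}$. The second holds because a product of $j$ uniform variables on $[0,1]$ is at most $a\le1$ with probability $a\sum_{i<j}\ln^i(1/a)/i!$.

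### 2.4 Cuts and hubs

Fix a scale $\ell$ and disjoint vertex sets $S,T$. A *$v$-cut* is an edge set of one of the following two forms:

- $E(X,\mathrm{In}_\ell(v)\setminus X)$, where $S\cap\mathrm{In}_\ell(v)\subseteq X\subseteq\mathrm{In}_\ell(v)\setminus\{v\}$;
- $E(\mathrm{Out}_\ell(v)\setminus X,X)$, where $T\cap\mathrm{Out}_\ell(v)\subseteq X\subseteq\mathrm{Out}_\ell(v)\setminus\{v\}$.

A $v$-cut exists because $v\notin S\cap T$. It may be empty. Let $\kappa_v(w)$ be the minimum $w$-weight of a $v$-cut, which two minimum-cut computations find. Directly from the definition,
$$\text{every $S$–$T$ path through $v$ of cost at most $\ell$ meets every $v$-cut.} \tag{2}$$

A *hub system with intensities $\beta_v$* has keys $U_v$ and $U_{v,u}$ for all $u,v\in V$. Whenever $U_vU_{v,u}\le\beta_v$, it contains a shortest $u$–$v$ path if $u\in\mathrm{In}_\ell(v)$, and a shortest $v$–$u$ path if $u\in\mathrm{Out}_\ell(v)$. Our nonzero intensities will be at least $n^{-O(1)}$. By (K2), the expected cost of the system is
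$$\tilde O\Big(n\ell\sum_v\beta_v\Big). \tag{3}$$

**Lemma 5.** Suppose that for each $v$, the set $F_v$ represents a weight vector $w_v$, and that $0\le q_v\le\kappa_v(w_v)$. Suppose also that $\sum_v\beta_vq_v\ge1$ and that all these data are independent of the hub keys. Then, except with probability at most $3n^{-10}$, there is a vertex $v$ with $U_v\le\beta_vq_v$ such that $F_v$ and the hub system together connect $S$ to $T$.

*Proof.* By (K1), we can choose $v$ with $0<U_v\le\beta_vq_v$. Let $X$ be the set of vertices of $\mathrm{In}_\ell(v)$ reachable from $S$ in $F_v$.

If $v\notin X$, then $E(X,\mathrm{In}_\ell(v)\setminus X)$ is a $v$-cut missing $F_v$, so $q_v\le|X|$. By (K1), some $u\in X$ has $U_{v,u}\le1/q_v$. Then $U_vU_{v,u}\le\beta_v$, and the system contains a $u$–$v$ path. So $S$ reaches $v$ in either case. Symmetrically, $v$ reaches $T$. ∎

## 3. The algorithm for one phase

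### 3.1 Variables

We maintain the following nondecreasing variables, each with a *price*. Variables of infinite price are omitted and read as zero.

| Variable | Index | Price |
|---|---|---|
| $x_e$ | edge $e$ | $c_e$ |
| $\pi_{uv}$ | vertices $u\ne v$ | $\operatorname{dist}(u,v)$ |
| $a_\sigma$ | $\sigma=(v_0,\dots,v_j)\in V^{j+1}$, $1\le j\le h$ | $\operatorname{dist}(v_j,v_{j-1})+n^{-2}$ |
| $b_\sigma$ | the same sequences | $\operatorname{dist}(v_{j-1},v_j)+n^{-2}$ |
| $\xi^v_e$ | scale, vertex $v$, edge $e$ | $c_eQ/L$ |
| $z_f$ | scale, edge $f$ | $A$ |
| $x^f_e$ | scale, edges $f,e$ | $c_e$ |

Informally, $x$ buys edges, $\pi$ buys shortest paths, and $a,b$ buy junction trees. The vector $\xi^v$ rents edges for root $v$. The variable $z_f$ opens the list of $f$, and $x^f$ buys edges for that list.

Write $w=(w_o)$ for the vector of all variables and $p=(p_o)$ for their prices. Let $M=n^{O(h)}$, with $M\ge n^2$, bound the number of variables. Initialize $\pi$ so that $p_ow_o=\alpha/n^2$, and all other variables so that $p_ow_o=1/M$. Put
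$$K=12\log_2n,\qquad \eta=\frac1{KM},\qquad \Gamma=\log_2(Mn^2),\qquad \tau=\alpha n^{1/h}\log^3n .$$

For each scale we also keep counters $y_{v,f}$, initially zero. The *weight of $v$ in the list of $f$* is
$$\omega_{f,v}=\frac{y_{v,f}}{\Gamma Qc_f}.$$

Let $F$ be a sample of $x$. For the current demand $(s,t)$, let $S$ be the set of vertices reachable from $s$ in $F$. Let $T$ be the set of vertices that reach $t$ in $F$.

### 3.2 Coverage functions

For a sequence $\sigma=(v_0,\dots,v_j)$, let $\sigma u$ be $\sigma$ with $u$ appended, and define
$$\phi(\sigma)=\begin{cases}a_\sigma\mathbf 1[v_h=s]& j=h,\\ \min\{a_\sigma,\sum_u\phi(\sigma u)\}&0<j<h,\\ \sum_u\phi(\sigma u)&j=0.\end{cases}$$
Define $\psi$ in the same way from $b$ and $t$. When $S\cap T=\emptyset$, the coverage functions are
$$\Phi_{\rm tree}=\sum_v\min\{\phi(v),\psi(v)\},\qquad \Phi_{\rm pair}=\sum_{u\in S,\,v\in T}\pi_{uv},$$
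and, for each scale,
$$\Phi_{\rm root}=\frac1L\sum_v\min\{Q,\kappa_v(x+\xi^v)\},\qquad
\Phi_{\rm list}=\sum_f\min\Big\{z_f,\ \frac1A\sum_v\omega_{f,v}\,\kappa_v(x^f)\Big\}.$$

Treat $S,T,\omega$ as constants. In $\Phi_{\rm tree}$, $\Phi_{\rm pair}$ or $\Phi_{\rm list}$, replace each minimum, including each minimum cut, by an argument attaining it at the current $w$. This gives a linear form $g\ge0$, which we call the *tight form*. It satisfies
$$g\cdot w=\Phi(w),\qquad g\cdot w'\ge\Phi(w')\quad\text{for all }w'\ge0. \tag{4}$$

### 3.3 The network

The *network* is the union of the following parts. It only grows with time. Different parts use separate keys and coins.

- **(N1)** The sample $F$.
- **(N2)** A shortest $u$–$v$ path whenever the key of the pair $(u,v)$ is at most $\pi_{uv}$.
- **(N3)** Give each sequence with $0\le j\le h$ a key. Let $\Pi_\sigma$ be the product of the keys of the nonempty prefixes of $\sigma$, including $\sigma$. For $j\ge1$, include a shortest $v_j$–$v_{j-1}$ path if $\Pi_\sigma\le a_\sigma$, and a shortest $v_{j-1}$–$v_j$ path if $\Pi_\sigma\le b_\sigma$.
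- **(N4)** For each scale, include a hub system with intensities $1/L$. Maintain a sample of each $\xi^v$, and include it if that system's key $U_v$ is at most $Q/L$.
- **(N5)** For each scale and edge $f$, draw a key $U_f$ and include a sample of $x^f/U_f$. If $U_f\le z_f$, also include a hub system with intensities $\omega_{f,v}/A$.

### 3.4 Serving a demand

The phase has one clock, which starts at zero. For each arriving demand, repeat the following.

**Test.** If $S\cap T\ne\emptyset$, or some coverage function is at least $1$, buy the network. If it connects $s$ to $t$, go to the next demand. If it does not, abort.

**Charge.** Otherwise, call $v$ *saturated* at a given scale if $\kappa_v(x+\xi^v)\ge Q$. Form a vector $g\ge0$, indexed by the variables, by adding these contributions.

- **(C1)** Add the tight forms of $\Phi_{\rm tree}$, $\Phi_{\rm pair}$ and every $\Phi_{\rm list}$.
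- **(C2)** For each scale and each unsaturated $v$, choose a minimum $v$-cut $C_v$ for $x+\xi^v$. For every $e\in C_v$, add $1/L$ to the coordinates of $x_e$ and $\xi^v_e$.
- **(C3)** For each scale and each saturated $v$ with $|T\cap\mathrm{Out}_\ell(v)|\le r$, add $1/\alpha$ to the coordinate of $x_e$ for every
$$e\in E\big(\mathrm{Out}_\ell(v)\setminus T,\ T\cap\mathrm{Out}_\ell(v)\big).$$
- **(C4)** For each scale and each $t'\in T$, add $1/L$ to the coordinate of $x_e$ for every
$$e\in E\big(S\cap\mathrm{In}_{2\ell}(t'),\ \mathrm{In}_{2\ell}(t')\setminus S\big).$$

**Step.** If $g\cdot w>K$, or the clock has reached $\tau$, abort. Otherwise set
$$w_o\leftarrow w_o(1+\eta g_o/p_o)$$
for every variable. Add $\eta$ to $y_{v,e}$ for each scale, each unsaturated $v$ and each $e\in C_v$. Update the samples and $S,T$, and advance the clock by $\eta$.

There are at most $\tau/\eta+1$ steps, so a phase runs in polynomial time.

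## 4. Proof of Proposition 3

For the analysis, let the run continue to the next demand even when a purchased network fails to connect $s$ to $t$. The actual run is a prefix of this run. The variables, counters and sets $S,T$ now depend only on the demands and the coins of $F$. They are therefore independent of all keys and of the coins of all other samples.

### 4.1 Consequences of the update rule

**Lemma 6.** Throughout the phase, $p\cdot w=O(\tau\log n)$, and the following hold.

(a) If a fixed vector $w^*\ge0$ satisfies $g\cdot w^*\ge1$ in every step of some collection, those steps take total time at most $\Gamma\,p\cdot w^*$.

(b) At every scale, $\omega_{f,v}\le1$ and $\sum_v\omega_{f,v}\le L/Q$.

*Proof.* A step increases $p\cdot w$ by $\eta\,g\cdot w\le\eta K$. Hence
$$p\cdot w\le1+\alpha+K(\tau+1)\le n^2.$$
Since $p_ow_o\ge1/M$ and $g_ow_o\le K$, we have $\eta g_o/p_o\le1$. Using $1+u\ge2^u$ on $[0,1]$, and the fact that $w_o$ grows by a factor of at most $Mn^2$, we obtain
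$$\sum_{\rm steps}\eta g_o\le\Gamma p_o. \tag{5}$$
Multiplying by $w_o^*$ and summing over $o$ proves (a).

Applying (5) to $\xi^v_f$ gives $y_{v,f}/L\le\Gamma c_fQ/L$. Applying it to $x_f$ gives $\sum_v y_{v,f}/L\le\Gamma c_f$. These are the two claims in (b). ∎

### 4.2 Cost

**Lemma 7.** The final network has expected $c$-cost $\tilde O(\tau)$.

*Proof.* By the definition of a sample and by (K2), parts (N1)–(N3) cost $\tilde O(\mathbb E[p\cdot w])$. For the other parts, condition on the evolution of the variables and counters.

In (N4), the hub system costs $\tilde O(n^2\ell/L)=\tilde O(\alpha)$ by (3). The sample of $\xi^v$ is included with probability at most $\Lambda Q/L$. It therefore contributes $\tilde O(\sum_e(c_eQ/L)\xi^v_e)$.

In (N5), edge $e$ is sampled with probability at most
$$\mathbb E\min\{1,\Lambda x^f_e/U_f\}=\Pr[U_fU'\le x^f_e]=\tilde O(x^f_e),$$
where $U'$ is an auxiliary key. The hub system of $f$ is included with probability at most $\Lambda z_f$. By (3), Lemma 6(b) and (1), its expected cost when included is $\tilde O(n\ell L/(QA))=\tilde O(A)$.

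Summing over all parts and scales gives $\tilde O(\alpha+\mathbb E[p\cdot w])=\tilde O(\tau)$. ∎

It remains to bound the probability of the three kinds of abort.

### 4.3 Purchased networks succeed

**Lemma 8.** With probability $1-o(1)$, every purchased network connects its demand.

*Proof.* By Lemma 4 and a union bound, we may assume that all samples represent their weights. This includes, for each $\xi^v$, the union of its sample with $F$, which is a sample of $x+\xi^v$. This event is independent of the hub keys.

If $S\cap T\ne\emptyset$, then $F$ serves the demand. Otherwise one of the following holds.

*Case $\Phi_{\rm pair}\ge1$.* By (K1), part (N2) connects $S$ to $T$.

*Case $\Phi_{\rm tree}\ge1$.* By (K1), some $v$ has $\Pi_{(v)}\le\min\{\phi(v),\psi(v)\}$. Suppose $\Pi_\sigma\le\phi(\sigma)$ and $j<h$. Then $\sum_u\phi(\sigma u)/\Pi_\sigma\ge1$, so (K1) gives a vertex $u$ with
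$$\Pi_{\sigma u}\le\phi(\sigma u)\le a_{\sigma u}.$$
After $h$ extensions we reach a sequence with positive $\phi$, which must end at $s$. Thus (N3) connects $s$ to $v$. In the same way it connects $v$ to $t$.

*Case $\Phi_{\rm root}\ge1$.* Apply Lemma 5 with $w_v=x+\xi^v$, $q_v=\min\{Q,\kappa_v(w_v)\}$ and $\beta_v=1/L$. The resulting vertex has $U_v\le Q/L$, so its sample is included in (N4).

*Case $\Phi_{\rm list}\ge1$.* By (K1), some $f$ satisfies
$$U_f\le z_f\qquad\text{and}\qquad\sum_v\frac{\omega_{f,v}}A\,\kappa_v(x^f/U_f)\ge1.$$
Its hub system is included in (N5). Apply Lemma 5 with $w_v=x^f/U_f$ and $q_v=\kappa_v(w_v)$.

Each case fails with probability $O(hn^{-10})$, and there are at most $n^2$ demands. ∎

### 4.4 Charges are small

**Lemma 9.** If $F$ represents $x$, then $g\cdot w\le K$.

*Proof.* All coverage functions are below $1$ when a charge is formed. So each tight form in (C1) contributes less than $1$. We bound the other contributions at a fixed scale.

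Rule (C2) contributes at most $\Phi_{\rm root}<1$.

There are fewer than $L/Q$ saturated vertices. Each cut in (C3) misses $F$, by the definition of $T$, so it has $x$-weight at most $r$. By (1), rule (C3) contributes at most $Lr/(Q\alpha)\le1$.

Each cut in (C4) misses $F$, by the definition of $S$. So (C4) contributes at most
$$\frac1L\sum_{t'\in T}|S\cap\mathrm{In}_{2\ell}(t')|.$$
By the initialization, each pair $(u,t')$ counted here has $\pi_{ut'}\ge\alpha/(2n^2\ell)=1/(2L)$. Since $\Phi_{\rm pair}<1$, there are fewer than $2L$ such pairs. The contribution is less than $2$.

There are at most $2\log_2n$ scales, so $g\cdot w\le2+10\log_2n\le K$. ∎

### 4.5 The clock does not run out

This is the main step, and it holds for every outcome of the randomness.

**Lemma 10.** If $B\ge\mathrm{OPT}$, the total time of all steps is less than $\tau$.

*Proof.* Let $H$ be the optimum, so $c(H)\le1$. Fix a simple path in $H$ for each demand. These paths have at most $n^4$ subpaths in total.

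For each scale there is a set $R_\ell\subseteq H$ of $O(\log n/\ell)$ edges meeting every such subpath of cost more than $\ell/2$. To see this, choose each $e\in H$ independently with probability $\min\{1,10c_e\ln n/\ell\}$. Each of these subpaths is missed with probability at most $n^{-5}$, and the expected size is at most $10\ln n/\ell$.

Consider a step. Let $P$ be the part of the current demand's fixed path that runs from its last vertex in $S$ to the next vertex in $T$. No interior vertex of $P$ lies in $S\cup T$. We classify the step by $P$. In each vector $w^*$ below, unspecified coordinates are zero.

**Case 1: $c(P)>1/\alpha$.** The demand's path passes through an endpoint $v$ of an edge of $R_{1/\alpha}$. There are $O(\alpha\log n)$ such vertices.

For each of them, $H$ contains an in-arborescence of cost at most $1$ spanning all vertices that reach $v$ in $H$. Apply height reduction to it. For each of its vertices $u$, list the tree path from the root $v$ to $u$, and pad the sequence with copies of $u$ until it has $h+1$ entries. Set $a^*_\sigma=1$ on all prefixes with at least two entries. Define $b^*$ in the same way from out-arborescences.

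In every step of this case, $\Phi_{\rm tree}(w^*)\ge1$. Moreover $p\cdot w^*=O(\alpha n^{1/h}\log n)$. By (4) and Lemma 6(a), these steps take time $O(\alpha n^{1/h}\log^2n)$.

**Case 2: $P$ is a single edge.** Set $\pi^*_{uv}=1$ for every edge $(u,v)\in H$. Then $\Phi_{\rm pair}(w^*)\ge1$ and $p\cdot w^*\le1$. These steps take time at most $\Gamma$.

In all remaining steps, $P$ has at least two edges and $n^{-2}\le c(P)\le1/\alpha$. Choose the scale with $\ell/2<c(P)\le\ell$. Then $P$ contains an edge of $R_\ell$, and at least one endpoint $v$ of that edge is interior to $P$. Fix such a $v$.

**Case 3: $v$ is saturated.** We claim that $g$ is at least $1/\alpha$ on the coordinate $x_e$ of some edge $e$ of $P$.

If $|T\cap\mathrm{Out}_\ell(v)|\le r$, the last edge of $P$ receives this charge from (C3).

Otherwise, consider the first edge of $P$, which leaves $S$. Both its endpoints lie in $\mathrm{In}_\ell(v)$. They therefore lie in $\mathrm{In}_{2\ell}(t')$ for every $t'\in T\cap\mathrm{Out}_\ell(v)$. Rule (C4) charges this edge at least $r/L$, which is at least $1/\alpha$ by (1).

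Taking $x^*=\alpha\mathbf 1_H$ in Lemma 6(a), these steps take time at most $\Gamma\alpha$.

For the last two cases, put $Y_v=\sum_{f\in H}y_{v,f}$, evaluated at scale $\ell$ just before the step.

**Case 4: $v$ is unsaturated and $Y_v<\alpha\ell$.** By (2), the cut $C_v$ meets $P\subseteq H$. So the step increases $Y_v$ by at least $\eta$. For fixed $\ell$ and $v$, these steps take time at most $\alpha\ell+\eta\le2\alpha\ell$. Each scale has $O(\log n/\ell)$ possible vertices $v$, so the total time is $O(\alpha\log^2n)$.

**Case 5: $v$ is unsaturated and $Y_v\ge\alpha\ell$.** Fix the scale and put $\lambda=\Gamma Q/(\alpha\ell)$. For each $f\in H$, set
$$z_f^*=\lambda c_f,\qquad (x^f)^*=\lambda c_fA\,\mathbf 1_H .$$
This vector does not depend on $v$ or on the step. By (2), $\kappa_v((x^f)^*)\ge\lambda c_fA$. Since $\omega_{f,v}\le1$,
$$\Phi_{\rm list}(w^*)\ \ge\ \sum_{f\in H}\lambda c_f\,\omega_{f,v}\ =\ \frac{\lambda Y_v}{\Gamma Q}\ \ge\ 1 .$$
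Its price is at most $2\lambda A=2\Gamma\alpha$. By (4) and Lemma 6(a), these steps take time at most $2\Gamma^2\alpha$ per scale.

The total over all cases is $O(\alpha n^{1/h}\log^2n+\alpha\log^3n)$, which is less than $\tau$ for large $n$. ∎

Lemma 7 gives the cost bound in Proposition 3. When $B\ge\mathrm{OPT}$, Lemmas 4, 8, 9 and 10 show that the phase aborts with probability $o(1)$. This proves Proposition 3 and Theorem 1. ∎

## 5. Unit costs: proof of Theorem 2

This section is independent of Sections 2–4. Let the lengths be $\lambda_e\in\{0,\dots,W\}$, where $1\le W\le n^{O(1)}$. We may assume each $D$ is an integer at most $nW$, so there are polynomially many demands. Unit-cost DSF is the case in which all lengths are zero.

Call $x\in\mathbb R_{\ge0}^E$ *feasible* if, for each demand, there is a distribution on simple $s$–$t$ paths $P$ of length at most $D$ with $\Pr[e\in P]\le x_e$ for all $e$. This is the flow LP of [11]. We use the following result.

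**Online LP [14, Section 3.1].** A deterministic polynomial-time online algorithm maintains a nondecreasing feasible $x$ with $\sum_e x_e=O(\log n)\,\mathrm{OPT}$.

Earlier analyses require the rounded LP to connect a demand in one application of cut counting. We only require each application to halve the number of missing edges, and then repeat the argument on a smaller vertex set.

### 5.1 Short certificates for missing edges

Given $F\subseteq E$, the *deficit* of a walk is its number of traversals of edges outside $F$. Put $J=\lceil\log_2(nW)\rceil+2$.

**Lemma 11.** To each $F\subseteq E$, $s\in Y\subseteq V$ and integer $0\le b\le n$, one can assign a set $Z\subseteq E\setminus F$ with the following properties.

(i) Let $P$ be a simple path that starts at $s$, stays in $Y$, and has at most $b$ edges in $Z$. Then every $v\in P$ is reached from $s$ by a walk of deficit at most $2bJ$ that is no longer than $P[s,v]$.

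(ii) Over all choices with $|Y|=y$, the set $Z$ takes at most $2^{O(y\log^2n)}$ values.

*Proof.* For $b=0$, let $d_0$ be distance from $s$ in $F[Y]$. Let $Z$ consist of the edges $(u,v)$ inside $Y$ with $d_0(v)>d_0(u)+\lambda_{uv}$. Both properties are immediate.

For $b\ge1$, we compute labels $d_i$ on $Y$ at levels $i=0,\dots,J-1$. Put $\theta_i=2^i/(2b)$. At level $i$, run Dijkstra's algorithm in $G[Y]$ with weights $\lambda_e+\theta_i\mathbf 1[e\notin F]$, modified as follows.

- Each label carries a walk from $s$ and a counter of the edges outside $F$ added during this level.
- A vertex settled with counter $2b$ is *full*, and its outgoing edges are not relaxed.
- Level $0$ starts from $s$ with label zero.
- Level $i+1$ starts from the vertices that are full at level $i$. Each keeps its walk, resets its counter, and takes the length of its walk as its initial label.

A finite label thus equals the length of its walk plus $\theta_i$ times its counter. Every such walk has deficit at most $2bJ$. If $u$ is not full at level $i$, then every edge $(u,v)$ inside $Y$ satisfies
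$$d_i(v)\le d_i(u)+\lambda_{uv}+\theta_i\mathbf 1[(u,v)\notin F]. \tag{6}$$

Let $Z$ consist of the edges $(u,v)$ inside $Y$ such that, at some level $i$, the vertex $u$ is not full and $d_i(v)>d_i(u)+\lambda_{uv}$. By (6), $Z$ misses $F$. It is determined by $Y$, the labels, and which vertices are full. There are $yJ$ labels, each infinite or a polynomially bounded multiple of $1/(2b)$. This proves (ii).

For (i), let $\operatorname{len}(u)$ be the length of $P[s,u]$, and let $\nu(u)\le b$ be its number of edges in $Z$. We show by induction along $P$ that each $u\in P$ has a level $i$ with
$$d_i(u)\le\operatorname{len}(u)+\tfrac12-2^{i-1}+\theta_i\nu(u). \tag{7}$$
This holds for $s$ at level $0$. Since $\theta_i\nu(u)\le2^{i-1}$, inequality (7) implies $d_i(u)\le\operatorname{len}(u)+\frac12$.

Suppose (7) holds and $u$ is full at level $i$. Then $2^i\le d_i(u)\le nW$, so level $i+1$ exists. Moreover,
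$$d_{i+1}(u)\le d_i(u)-2^i\le\operatorname{len}(u)+\tfrac12-2^i .$$
So (7) also holds at level $i+1$. Repeating this, we may assume that $u$ is not full. Then (6) and the definition of $Z$ give (7) for the next vertex of $P$.

The walk attached to the label in (7) has length at most $\operatorname{len}(u)+\frac12$. Lengths are integers, so (i) follows. ∎

### 5.2 Connected, or many vertices of small deficit

Let $\rho=C\sqrt n\log^4n$ for a sufficiently large constant $C$. Give each edge an independent exponential threshold of mean $1$. Let $F$ consist of the edges whose threshold is at most $\rho x_e$.

For a demand $(s,t,D)$, let $V_m$ be the set of vertices $v$ admitting an $s$–$v$ walk and a $v$–$t$ walk, each of deficit at most $m$, with total length at most $D$. Shortest walks of bounded deficit, and hence $V_m$, can be computed in polynomial time by dynamic programming. Let $\mathcal M=\{1,2,4,\dots,2^{\lceil\log_2n\rceil}\}$.

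**Lemma 12.** With probability at least $1-n^{-3}$, the following holds for every demand once $x$ has been updated for it. Either $F$ serves the demand, or $|V_m|>m\sqrt n$ for some $m\in\mathcal M$. The same holds if the final $x$ is used for all demands.

*Proof.* The vector $x$ is independent of the thresholds. A fixed set $Z$ therefore misses $F$ with probability $e^{-\rho x(Z)}$. Take a union bound over the demands and over the sets in Lemma 11(ii), for both $G$ and its reverse. With the stated probability, every such set that misses $F$ satisfies
$$x(Z)=O(|Y|\log^2n/\rho), \tag{8}$$
where the hidden constant does not depend on $C$.

Suppose $|V_m|\le m\sqrt n$ for all $m\in\mathcal M$. Draw $P$ from the demand's path distribution. It always lies in $V_m$ for the largest $m$.

Fix $m\in\mathcal M$. We bound the probability that $P$ lies in $V_m$ but not in $V_{\lfloor m/2\rfloor}$. We may assume $s,t\in V_m$. Put $b=\lfloor m/(4J)\rfloor$. Apply Lemma 11 with $Y=V_m$, once from $s$ and once from $t$ in the reverse graph. Let $Z$ be the union of the two resulting sets.

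If $P\subseteq V_m$ and $|P\cap Z|\le b$, then $P\subseteq V_{\lfloor m/2\rfloor}$, because $2bJ\le\lfloor m/2\rfloor$. Markov's inequality and (8) give
$$\Pr\big[P\subseteq V_m,\ P\not\subseteq V_{\lfloor m/2\rfloor}\big]\le\frac{x(Z)}{b+1}=O\Big(\frac{J\sqrt n\log^2n}{\rho}\Big)=O\Big(\frac1{C\log n}\Big).$$
For large $C$, these probabilities sum to less than $1$ over $m\in\mathcal M$. So some $P$ lies in $V_0$. A nonempty $V_0$ means that $F$ serves the demand. ∎

### 5.3 The algorithm

For each $m\in\mathcal M$, independently make each vertex an *$m$-hub* with probability $\min\{1,C\ln n/(m\sqrt n)\}$. The *excess* of a $u$–$v$ walk is its length minus $d_G(u,v)$.

When a demand arrives, update $x$ and buy $F$. If the demand is still unserved, find $m\in\mathcal M$ and an $m$-hub $v\in V_m$. The hubs are independent of $F$. By Lemma 12 and a union bound, such a hub exists for every unserved demand with probability at least $1-n^{-2}$. If none exists, buy a shortest $s$–$t$ path. These fallback purchases add at most $1$ to the expected cost.

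For each terminal, value of $m$, $m$-hub and direction, we store one purchased walk. Compute the current shortest $s$–$v$ walk of deficit at most $m$. Buy and store it if no walk is stored, or if the stored walk's excess is more than $1+\delta$ times its excess. Do the same for $v$–$t$.

**Length.** The two current shortest walks have total length at most $D$. By the triangle inequality, their total excess is at most $D-d_G(s,t)$. The stored walks therefore have total length at most $D+\delta(D-d_G(s,t))$.

**Cost.** We have $\mathbb E|F|\le\rho\sum_e x_e=O(\sqrt n\log^5n)\,\mathrm{OPT}$.

Excesses are integers in $[0,nW]$, so each stored walk is replaced $O(\delta^{-1}\log n)$ times. Each purchase adds at most $m$ edges. There are at most $2\,\mathrm{OPT}$ terminals, and the expected number of $m$-hubs is $O(\sqrt n\log n/m)$. Summing over $m$, the stored walks cost $O(\delta^{-1}\sqrt n\log^3n)\,\mathrm{OPT}$ in expectation. This proves part 2.

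Offline, compute the final $x$ and $F$ before serving any demand. Every stored walk then remains shortest among walks of deficit at most $m$, so each distance bound is met exactly. This proves part 1. ∎

## 6. Open problems

We do not know whether arbitrary costs admit ratio $n^{1/2+\varepsilon}$. We also do not know whether the slack in Theorem 2(2) can be removed for general distance bounds.
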